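\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{ntn}{Notation}[section]
\newtheorem{dfn}[ntn]{Definition}
\theoremstyle{plain}
\newtheorem{lem}[ntn]{Lemma}
\newtheorem{prp}[ntn]{Proposition}
\newtheorem{thm}[ntn]{Theorem}
\newtheorem{cor}[ntn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[ntn]{Remark}
\newtheoremstyle{athm}{}{}{\itshape}{}{\scshape}{}{.5em}{\thmnote{#3}}
\theoremstyle{athm}
\newtheorem*{athm}{}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Bb}{\overline{B}}
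\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\arr}{\rightarrow}
\newcommand{\larr}{\longrightarrow}

\begin{document}

\title{Milnor's isomorphism conjecture implies Friedlander's}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group and $l$ a prime. We prove that
Milnor's conjecture on the mod $l$ homology of the discrete group
$G(\C)$ implies Friedlander's conjecture for $G$ over every
algebraically closed field of characteristic different from $l$. The
implication holds in any given range of degrees. Its proof rests on a
specialization map for the unstable homology of $G$, constructed from the
Bruhat--Tits building. We also show that Milnor's conjecture is
equivalent to rigidity for strictly henselian local $\q$-algebras, and
that for the general linear groups it is equivalent to superlinear
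vanishing of the homology of the Steinberg module.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field
$F$, and let $l$ be a prime which is invertible in $F$. Friedlander's
Isomorphism Conjecture asserts that the natural map
\[
c_F: H^i_{\et}(BG_F,\z/l) \larr H^i(G(F),\z/l)
\]
is bijective, where $G(F)$ is regarded as a discrete group \cite{FM}. For
$F=\C$ the left side is the singular cohomology of the classifying space
of the Lie group $G(\C)$, and the assertion is Milnor's conjecture for this
group \cite{milnor}. We refer to \cite[Chap.~5]{knudson} for a survey.

The conjecture was proved for $F=\Fbar$ by Friedlander and Mislin
\cite{FM}, and for the stable general linear group by Suslin
\cite{suslin83,suslin84}. Mirzaii \cite{mirzaii} related the first
unstable case to the divisibility of the higher pre-Bloch groups. His
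conjecture on these groups was proved by Galatius, Kupers and
Randal-Williams, who showed that $H_d(\GL_n(F),\GL_{n-1}(F);\z/l)=0$ for
$d<5n/3$ \cite{GKRW}. An approach through $\mathbb{A}^1$-homotopy theory
was proposed by Morel \cite{morel}.

The conjecture is a separate problem in each characteristic. A compactness
argument lets one pass, in a fixed degree, from $\C$ to fields of very
large characteristic. It says nothing about a given prime $p$, and there
is no evident way to lift a cycle from characteristic $p$ to
characteristic zero. We show that the complex case nevertheless contains
all the others.

\begin{athm}[{\bf Theorem \ref{main}.}]
Let $G$ be a split reductive group scheme over $\z$, let $l$ be a prime
and let $d\ge 0$. The following conditions are equivalent.
\par {\rm (i)} The map $c_\C$ is bijective in degrees $\le d$.
\par {\rm (ii)} The map $c_F$ is bijective in degrees $\le d$ for every
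algebraically closed field $F$ of characteristic different from $l$.
\par {\rm (iii)} Let $R$ be a strictly henselian local ring with residue
field $k$, which is either a $\q$-algebra or a perfect ring of
characteristic $p\ne l$. Then $H_i(G(R),\z/l)\arr H_i(G(k),\z/l)$ is
bijective for $i\le d$.
\par {\rm (iv)} For $i\le d$ the dimension of $H_i(G(\C),\z/l)$ is less
than $2^{\aleph_0}$.
\end{athm}

The main point is (i) $\Rightarrow$ (ii) in positive characteristic. It
shows that a counterexample over any algebraically closed field would give
a counterexample to Milnor's conjecture for the same group, in the same or
a lower degree. The implication (iii) $\Rightarrow$ (i), and cardinality
criteria of the type (iv), go back to Jardine (see \cite{jardine} and
\cite[Chap.~5]{knudson}). As far as we know, (i) $\Rightarrow$ (ii) and
(i) $\Rightarrow$ (iii) are new. We do not prove the conjecture itself.

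The proof does not lift cycles. We encode the conjecture as the vanishing
of a single class in the Galois cohomology of the generic points of the
varieties $G^m$. This is a generic form of Suslin's universal homotopy
\cite{suslin84}. The class is then carried from characteristic zero to
characteristic $p$ by the following unconditional result. The admissible
fields in it are defined in Section \ref{spec}.

\begin{athm}[{\bf Theorem \ref{specialization}.}]
Let $K$ be an admissible algebraically closed valued field, with valuation
ring $V$ and residue field $k$ of characteristic $p\neq l$. Then
$H_*(G(V),\z/l)\arr H_*(G(k),\z/l)$ factors through $H_*(G(K),\z/l)$,
naturally in $K$ and at the level of complexes.
\end{athm}

For the general linear groups the conjecture also follows from a weak
asymptotic statement. The homology of $\GL_n$ with coefficients in the
Steinberg module $\St_n$ is known to vanish in a range linear in $n$
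\cite{APS,GKRW}. Any superlinear range would be enough.

\begin{athm}[{\bf Theorem \ref{gap}.}]
Exactly one of the following holds.
\par {\rm (i)} Milnor's conjecture with coefficients $\z/l$ holds for all
$\GL_n(\C)$, and $H_j(\GL_n(\C),\St_n\otimes\z/l)=0$ for all $j<n(n-1)$.
\par {\rm (ii)} There are $n\ge1$ and $j\ge 0$ such that
$H_{mj}(\GL_{mn}(\C),\St_{mn}\otimes \z/l)\neq 0$ for every $m\ge1$.
\end{athm}

The generic class is introduced in Section \ref{generic}, where we prove
that its vanishing is equivalent to rigidity.

Section \ref{spec} contains the construction of the specialization map.

The two are combined in Section \ref{finite} to prove Theorem \ref{main}.

Section \ref{steinberg} is devoted to the general linear groups, and
Section \ref{general} to more general groups and coefficients.

\subsection*{Notation}
The prime $l$ is fixed, and from now on chains and homology have
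coefficients in $\z/l$. By $B(\Gamma)$ we mean the bar complex of a group
or groupoid $\Gamma$. For a simplicial groupoid it means the total complex
of the bar complexes. If $\Gamma$ acts on a set $X$, then $X/\!/\Gamma$ is
the action groupoid. Complexes are graded homologically, and
$\tau_{\le d}$ is the truncation which keeps the homology in degrees
$\le d$.

The group scheme $G$ is split reductive over $\z$, with connected fibres.
It has split maximal torus $T$, whose normalizer is $N$, and Weyl group
$W$. We denote by $F_0$ either $\Qbar$ or $\Fbar$ with $p\neq l$. For a
nonzero $F_0$-algebra $R$ we put
\[
\Bb(R)=B(G(R))/B(G(F_0)),\qquad \Hb_i(R)=H_i(\Bb(R)).
\]

\section{The generic class}\label{generic}

The first two lemmas are standard.

\begin{lem}\label{inj}
Let $R\arr R'$ be a homomorphism of nonzero $F_0$-algebras. Suppose that
$R'$ is a filtered colimit of $R$-algebras, each of which admits an
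$R$-algebra homomorphism to $R$. Then $H_i(G(R))\arr H_i(G(R'))$ and
$\Hb_i(R)\arr \Hb_i(R')$ are injective.
\end{lem}
\begin{proof}
Both functors commute with filtered colimits, and a filtered colimit of
split injections is injective.
\end{proof}

By the Nullstellensatz the lemma applies whenever $R$ is an algebraically
closed field. In particular, for every nonzero $F_0$-algebra $R$ there is
an exact sequence
\begin{equation}\label{ses}
0\arr H_i(G(F_0))\arr H_i(G(R))\arr \Hb_i(R)\arr 0.
\end{equation}

\begin{lem}\label{continuum}
If $\dim \Hb_i(\C)<2^{\aleph_0}$, then $\Hb_i(F)=0$ for every
algebraically closed field $F$ of characteristic zero.
\end{lem}
\begin{proof}
There is an algebraically closed subfield $F_1\subset \C$ of cardinality
less than $2^{\aleph_0}$ such that $\Hb_i(F_1)\arr\Hb_i(\C)$ is
surjective. Every element of $\Hb_i(F)$ comes from some $z\in\Hb_i(F_2)$,
where $F_2$ is algebraically closed of finite transcendence degree. Embed
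$F_2$ in $\C$ so that it is algebraically independent of $F_1$ over
$\Qbar$.

In $\Hb_i(\C)$ the class $z$ equals the image of some $w\in\Hb_i(A_1)$,
where $A_1\subset F_1$ is a finitely generated $\Qbar$-algebra. This
equality holds in $\Hb_i(A)$ for a finitely generated $F_2$-algebra
$A\subset \C$ containing $A_1\otimes_{\Qbar}F_2$. The image of $\Spec\,A$
in $\Spec(A_1\otimes F_2)$ contains a dense open subset, and the
$\Qbar$-points of $\Spec\,A_1$ are dense in $\Spec(A_1\otimes F_2)$. Hence
there is an $F_2$-algebra homomorphism $A\arr F_2$ which maps $A_1$ into
$\Qbar$. It fixes $z$, and it kills $w$ because $\Hb_i(\Qbar)=0$. So
$z=0$.
\end{proof}

Let $k_m$ be the perfect closure of the function field $F_0(G^m)$, and put
$\eta_m=\Spec\,k_m$. The face maps $d_i:G^m\arr G^{m-1}$ of the nerve of
$G$ are dominant, so $\eta_\bullet$ is a semi-simplicial scheme.

An \'etale sheaf $\mathcal F$ on $\eta_\bullet$ consists of sheaves on the
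schemes $\eta_m$ together with compatible pull-back maps $d_i^*$. For a
bounded complex $\mathcal F$, the hypercohomology
$\HH^*(\eta_\bullet,\mathcal F)$ is computed by the total complex of the
complexes $R\Gamma(\eta_m,\mathcal F)$. Thus there is a convergent
spectral sequence
\begin{equation}\label{ss}
E_1^{m,j}=\HH^j(\eta_m,\mathcal F)\ \Longrightarrow\
\HH^{m+j}(\eta_\bullet,\mathcal F)
\end{equation}
(see \cite[\S5]{deligne}). The same applies to any semi-simplicial scheme.

Sheafifying the functor $\Bb$ gives a complex of sheaves on
$\eta_\bullet$, which we also denote by $\Bb$. Its stalk on $\eta_m$ is
$\Bb(\bar k_m)$. The generic point of $G^m$ is an element of $G(k_m)^m$,
so it is an $m$-chain $\sigma_m$ of $B(G(k_m))$. By the definition of the
bar differential,
\begin{equation}\label{cocycle}
\partial\sigma_m=\sum_{i=0}^m(-1)^i d_i^*\sigma_{m-1}.
\end{equation}
Hence the chains $\sigma_m$ form, with the usual signs, a cocycle of total
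degree zero.

\begin{dfn}
The class $u_d\in \HH^0(\eta_\bullet,\tau_{\le d}\Bb)$ of this cocycle is
called the \emph{generic class} of $G$ over $F_0$.
\end{dfn}

\begin{prp}\label{criterion}
For a fixed $F_0$ the following conditions are equivalent.
\par {\rm (a)} $\Hb_i(F)=0$ for $i\le d$ and every algebraically closed
field $F\supseteq F_0$.
\par {\rm (b)} $u_d=0$.
\par {\rm (c)} $\Hb_i(R)=0$ for $i\le d$ and every strictly henselian
local $F_0$-algebra $R$, assumed perfect if $F_0=\Fbar$.
\end{prp}
\begin{proof}
Clearly (c) implies (a). If (a) holds, then $\tau_{\le d}\Bb$ has acyclic
stalks, which gives (b). Assume (b), and let $R$ be as in (c). Its residue
field $k$ is algebraically closed.

We may assume that $k$ has infinite transcendence degree over $F_0$. To
see this, localize $R[t_1,t_2,\dots]$ at the ideal generated by the
maximal ideal of $R$. Let $R'$ be the strict henselization of this ring,
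or its perfection in positive characteristic. Then $R'$ is a filtered
colimit of smooth $R$-algebras with nonempty closed fibre, or of their
perfections. These have $R$-points by Hensel's lemma. So by Lemma
\ref{inj} we may replace $R$ with $R'$.

Let $E_m\subset G(R)^m$ be the set of tuples whose reduction in $G(k)^m$
lies over the generic point of $G^m_{F_0}$. Equivalently, $E_m$ is the set
of $F_0$-algebra homomorphisms $k_m\arr R$. These sets form a
semi-simplicial set $E_\bullet$. We claim that the inclusion
\[
\iota:\z/l[E_\bullet]\larr B(G(R))
\]
is a quasi-isomorphism. Its source is the complex of $G(R)$-coinvariants
of the complex spanned by the tuples $(g_0,\dots,g_m)$ with
$(g_0^{-1}g_1,\dots,g_{m-1}^{-1}g_m)\in E_m$. This is a complex of free
$\z/l[G(R)]$-modules. Given finitely many such tuples, choose $g\in G(R)$
whose reduction is generic over the field generated by $F_0$ and the
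coordinates of the reductions of their entries. Then all the tuples
$(g,g_0,\dots,g_m)$ belong to the complex. So every reduced cycle bounds,
the complex is a free resolution of $\z/l$, and the claim follows.

Now consider the evaluation morphism of semi-simplicial schemes
\[
e:\coprod_{E_\bullet}\Spec\,R\larr \eta_\bullet .
\]
On each copy of $\Spec\,R$, the complex $e^*\Bb$ maps naturally to the
sheafification of $\Bb$ on that copy. Since $R$ is strictly henselian,
taking global sections is exact, and the global sections of this
sheafification are $\Bb(R)$. We obtain a homomorphism
\[
\HH^0(\eta_\bullet,\tau_{\le d}\Bb)\larr
H^0\,\mathrm{Hom}^\bullet\big(\z/l[E_\bullet],\tau_{\le d}\Bb(R)\big).
\]
The pull-back of $\sigma_m$ to the copy indexed by $x\in E_m$ is the chain
$x$. Therefore $u_d$ is sent to the homotopy class of the composite
\[
\z/l[E_\bullet]\overset{\iota}{\larr}B(G(R))\larr\tau_{\le d}\Bb(R).
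\]
By (b) this composite is null-homotopic. By the claim and (\ref{ses}) it
is surjective on homology. Hence $\Hb_i(R)=0$ for $i\le d$.
\end{proof}

\section{The specialization map}\label{spec}

Fix a prime $p\ne l$. Let $K_0$ be the field $\Qbar$ with a valuation such
that $p$ has value $1$. Fix also a homomorphism $\q\arr K_0^*$,
$r\mapsto p^r$, with $p^1=p$.

We call a valued extension $K$ of $K_0$ \emph{admissible} if it is
algebraically closed and is a directed union of discretely valued
subfields. Its value group is then $\q$. In this section $K$ is
admissible, $V$ is its valuation ring and $k$ is its residue field.

Put $A=X_*(T)\otimes\q$. Each $\lambda\in A$ gives an element
$\lambda(p)\in T(K_0)$. Let $o$ be the base point of $G(K)/G(V)$. The
subset $\{\lambda(p)o:\lambda\in A\}$ and its translates under $G(K)$ are
called \emph{apartments}. Let $X_m$ be the set of tuples
$(x_0,\dots,x_m)$ of points of $G(K)/G(V)$ which lie in a common
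apartment. These sets form a simplicial set $X_\bullet$ with an action of
$G(K)$.

We use the following facts about the extended Bruhat--Tits building of $G$
over a discretely valued subfield $K'\subset K$ (see \cite[\S7.4]{BT} and
\cite[\S\S2--3]{tits}).
\begin{enumerate}
\item[(B1)] It is the product of a real vector space and the reduced
building. The latter is a contractible cell complex which is covered by
its apartments. A finite intersection of apartments is a convex
subcomplex, and so is empty or contractible.
\item[(B2)] If a subset $\Omega$ of the standard apartment is carried into
the standard apartment by $g\in G(K')$, then $g$ agrees on $\Omega$ with
an element of $N(K')$.
\item[(B3)] The stabilizer of the origin is $G(V\cap K')$, and the
buildings embed equivariantly in one another as $K'$ grows.
\end{enumerate}
Since the value group of $K$ is $\q$, the group $T(K)$ acts transitively
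on the rational points of the standard apartment. So $G(K)/G(V)$ is the
set of rational points of the union of these buildings, and the two uses
of the word apartment agree.

\begin{lem}\label{acyclic}
The simplicial set $X_\bullet$ is contractible.
\end{lem}
\begin{proof}
It is the directed union of simplicial sets $X_\bullet(K')$, where a
simplex of $X_\bullet(K')$ is a tuple of rational points in one apartment
of the building over $K'$. Each apartment gives a contractible simplicial
subset, consisting of all tuples of its rational points. A finite
intersection of these subsets is empty or contractible. By (B1) it is
nonempty exactly when the apartments meet, because they then share a
vertex of the reduced building. By the nerve theorem
\cite[Thm.~10.6]{bjorner}, both $X_\bullet(K')$ and the reduced building
are homotopy equivalent to the nerve of the covering by apartments.
\end{proof}

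For $x=go$ let $G_x^+$ be the conjugate by $g$ of the kernel of
$G(V)\arr G(k)$. We define a simplicial groupoid $\cR_\bullet$ as follows.
The objects of $\cR_m$ are the elements of $X_m$. The set of morphisms
from $x=(x_0,\dots,x_m)$ to $x'$ is
\[
\{g\in G(K): gx=x'\}\Big/\bigcap_{i=0}^m G_{x_i}^+ .
\]
Deleting an entry of $x$ enlarges the intersection, so the face maps are
well defined. The automorphism group of $o$ in $\cR_0$ is $G(k)$. Hence we
have a commutative diagram of complexes
\begin{equation}\label{diagram}
\begin{array}{ccccc}
B(G(V))&\larr& B(X_\bullet/\!/G(K))&\overset{\alpha}{\larr}&B(G(K))\\
\big\downarrow&&\big\downarrow&&\\
B(G(k))&\overset{\beta}{\larr}&B(\cR_\bullet)&&
\end{array}
\end{equation}
which is natural for embeddings of admissible fields over $K_0$. The
composite of the upper row is induced by the inclusion $V\subset K$.

For $\lambda=(\lambda_0,\dots,\lambda_m)\in A^{m+1}$ put
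$t_i=\lambda_i(p)$ and $x_\lambda=(t_0o,\dots,t_mo)$. Let
$L_\lambda\subset G$ be the centralizer of the differences
$\lambda_i-\lambda_j$. It is a split Levi subgroup, smooth over $\z$. The
automorphism group $\Gamma_\lambda$ of $x_\lambda$ in $\cR_m$ is the image
of the homomorphism
\[
\bigcap_i t_iG(V)t_i^{-1}\larr G(k)^{m+1},\qquad
g\mapsto(\bar g_0,\dots,\bar g_m),\quad g_i=t_i^{-1}gt_i ,
\]
where the bar denotes reduction. Taking $g=t_0ht_0^{-1}$ with
$h\in L_\lambda(V)$, we see that $\Gamma_\lambda$ contains the diagonal
copy of $L_\lambda(k)$.

\begin{lem}\label{levi}
The inclusion $L_\lambda(k)\subset\Gamma_\lambda$ induces an isomorphism
on homology.
\end{lem}
\begin{proof}
Choose a closed embedding of $G$ in a general linear group over $\z$ such
that $T$ is diagonal. For $\mu\in A$, write $\mu(a)\in\q$ for the weight
of $\mu$ on the $a$-th basis vector. With $\delta=\lambda_j-\lambda_i$,
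the matrix entries satisfy
\begin{equation}\label{entries}
(g_j)_{ab}=p^{\,\delta(b)-\delta(a)}(g_i)_{ab}.
\end{equation}
Write $a\sim b$ if $\delta(a)=\delta(b)$ for all the differences $\delta$.
Put $\mu_i=\sum_j(\lambda_j-\lambda_i)$.

Suppose that $(\bar g_i)_{ab}\ne0$. Since all the $g_j$ are integral, the
exponent in (\ref{entries}) is nonnegative for every $j$. Thus
$\mu_i(b)\ge\mu_i(a)$, with equality only if $a\sim b$. So $\bar g_i$ is
block triangular for the grading given by $\mu_i$, and its block diagonal
part consists of its entries with $a\sim b$. By (\ref{entries}) these
entries do not depend on $i$. Call the resulting matrix $\rho(g)$.

The map $\rho$ is a homomorphism. The matrix $\rho(g)$ is a limit of
conjugates of $\bar g_i$ under a one-parameter subgroup of $T$, so it lies
in $G(k)$. It commutes with the differences, so it lies in
$L_\lambda(k)$. Hence $\rho$ is a retraction
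$\Gamma_\lambda\arr L_\lambda(k)$. Its kernel is contained in a finite
product of groups of unitriangular matrices over $k$. The kernel is
therefore a locally finite $p$-group, and its reduced homology vanishes
because $l\neq p$. The Lyndon--Hochschild--Serre spectral sequence
finishes the proof.
\end{proof}

\begin{thm}\label{specialization}
The maps $\alpha$ and $\beta$ in {\rm(\ref{diagram})} are
quasi-isomorphisms. Consequently there is a natural homomorphism
$H_*(G(K))\arr H_*(G(k))$ whose composite with $H_*(G(V))\arr H_*(G(K))$
is induced by reduction.
\end{thm}
\begin{proof}
For $\alpha$ this is Lemma \ref{acyclic}. For $\beta$ we introduce another
simplicial groupoid $\cS_\bullet$. The objects of $\cS_m$ are the elements
of $A^{m+1}$. A morphism $\lambda\arr\lambda'$ is an element $h\in G(k)$
such that
\begin{equation}\label{conj}
h(\lambda_i-\lambda_j)h^{-1}=\lambda_i'-\lambda_j'
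\qquad\text{for all } i,j,
\end{equation}
as rational cocharacters of $G_k$. Faces and degeneracies delete and
repeat entries, and leave $h$ unchanged. The automorphism group of
$\lambda$ is $L_\lambda(k)$. In particular the object $0$ of $\cS_0$ gives
a map $B(G(k))\arr B(\cS_\bullet)$.

\smallskip
\emph{Step 1: $B(G(k))\arr B(\cS_\bullet)$ is a quasi-isomorphism.}
Let $Y_m$ be the set of $m$-tuples of rational cocharacters of $G_k$ which
factor through a common maximal torus. Then $Y_\bullet$ is the union, over
all maximal tori $T'$, of the nerves of the groups $X_*(T')\otimes\q$. A
finite intersection of these nerves is the nerve of a $\q$-vector space,
and so has the homology of a point. By the Mayer--Vietoris sequence
$Y_\bullet$ has the homology of a point. As $Y_0$ is a point,
$B(G(k))\arr B(Y_\bullet/\!/G(k))$ is a quasi-isomorphism.

The rule
$\lambda\mapsto(\lambda_1-\lambda_0,\dots,\lambda_m-\lambda_{m-1})$
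defines a simplicial functor $\cS_\bullet\arr Y_\bullet/\!/G(k)$. In each
degree it is fully faithful by definition, and essentially surjective
because maximal tori are conjugate. This proves Step 1.

\smallskip
\emph{Step 2: a simplicial functor $\cS_\bullet\arr\cR_\bullet$.}
If $h$ satisfies (\ref{conj}), then $T$ and $h^{-1}Th$ are maximal tori of
$L_\lambda$ over $k$. Hence $h\in N(k)L_\lambda(k)$. Since $N$ and
$L_\lambda$ are smooth and $V$ is henselian, $h$ has a lift
$\tilde h\in G(V)$ which satisfies (\ref{conj}) over $V$. Two such lifts
differ by an element of the kernel of $L_\lambda(V)\arr L_\lambda(k)$. By
(\ref{conj}) the element
\[
g=\lambda_i'(p)\,\tilde h\,\lambda_i(p)^{-1}\in G(K)
\]
does not depend on $i$. It carries $x_\lambda$ to $x_{\lambda'}$, and its
class as a morphism of $\cR_m$ does not depend on the lift. So
$\lambda\mapsto x_\lambda$, $h\mapsto g$ is a functor. It commutes with
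faces and degeneracies, because $g$ is independent of $i$. The map $\beta$
is the composite $B(G(k))\arr B(\cS_\bullet)\arr B(\cR_\bullet)$.

\smallskip
\emph{Step 3: $B(\cS_m)\arr B(\cR_m)$ is a quasi-isomorphism.}
Since every morphism lies in $N(k)L_\lambda(k)$, the isomorphism classes
of $\cS_m$ are the orbits of $A\rtimes W$ on $A^{m+1}$. Every object of
$\cR_m$ is isomorphic to some $x_\lambda$, and $N(K)$ acts on the standard
apartment through $A\rtimes W$. So by (B2) the isomorphism classes of
$\cR_m$ are the same orbits. On automorphism groups the functor is the
inclusion of Lemma \ref{levi}. This proves Step 3, and with it the
theorem.
\end{proof}

\section{Change of characteristic}\label{finite}

\begin{prp}\label{transfer}
Suppose that $\Hb_i(K)=0$ for $i\le d$ and every algebraically closed
field $K$ of characteristic zero. Then $\Hb_i(F)=0$ for $i\le d$ and every
algebraically closed field $F$ of characteristic $p\neq l$.
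\end{prp}
\begin{proof}
Let $\eta_\bullet$ and $u_d$ be the objects of Section \ref{generic} for
$F_0=\Fbar$. By Proposition \ref{criterion} it is enough to prove that
$u_d=0$.

Let $V_0$ be the valuation ring of $K_0$. We identify its residue field
with $\Fbar$. Consider the local ring of $G^m_{V_0}$ at the generic point
of the closed fibre. It is the union of the corresponding local rings for
the number fields in $K_0$. As $G$ is smooth, each of these is a discrete
valuation ring with the same uniformizer as the number field. So the union
is a valuation ring with value group $\q$ and residue field $\Fbar(G^m)$.

Let $V_m$ be its henselization, $K_m$ the fraction field of $V_m$, and
$\xi_m=\Spec\,K_m$. The face maps $G^m\arr G^{m-1}$ are smooth and
surjective, so they induce embeddings of valued fields $K_{m-1}\arr K_m$.
Thus $\xi_\bullet$ is a semi-simplicial scheme. The algebraic closure
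$\bar K_m$ is algebraic over the discretely valued field $\q(G^m)$. It is
therefore admissible, and its residue field is $\bar k_m$.

There are exact sequences
\[
1\arr I_m\arr\Gal(\bar K_m/K_m)\arr\Gal(\bar k_m/k_m)\arr1 .
\]
Since the value group of $K_m$ is divisible, the inertia group $I_m$ has
trivial tame quotient and is a pro-$p$ group \cite[Chap.~5]{EP}. Inflation
along these surjections is compatible with the face maps. It defines an
exact functor $\pi^*$ from sheaves on $\eta_\bullet$ to sheaves on
$\xi_\bullet$. A pro-$p$ group has no higher cohomology with coefficients
in a discrete $\z/l$-module. So, by the Hochschild--Serre spectral
sequence and (\ref{ss}), the map
\begin{equation}\label{inflation}
\pi^*:\HH^0(\eta_\bullet,\tau_{\le d}\Bb)\larr
\HH^0(\xi_\bullet,\pi^*\tau_{\le d}\Bb)
\end{equation}
is bijective.

Now evaluate the diagram (\ref{diagram}) on the algebraic closures of the
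fields $K_m$. A generator of any of its complexes is described by finitely
many elements of $\bar K_m$, so the Galois actions are discrete. By
naturality we obtain a diagram of complexes of sheaves on $\xi_\bullet$.
Divide each complex by the constant subcomplex given by its value at
$K_0$, and apply $\tau_{\le d}$. The result is a commutative diagram
\[
\begin{array}{ccccc}
\mathcal F_V&\larr&\mathcal F_X&\overset{\alpha}{\larr}&\mathcal F_K\\
\big\downarrow&&\big\downarrow&&\\
\pi^*\tau_{\le d}\Bb&\overset{\beta}{\larr}&\mathcal F_{\cR}.&&
\end{array}
\]
By Theorem \ref{specialization}, applied to $\bar K_m$ and to $K_0$, the
maps $\alpha$ and $\beta$ are quasi-isomorphisms. The stalks of
$\mathcal F_K$ are the complexes $\tau_{\le d}\Bb(\bar K_m)$, which are
acyclic by hypothesis. Hence $\mathcal F_X$ is acyclic, and the left
vertical map induces zero on hypercohomology.

The tautological point of $G^m(V_m)$ is an $m$-chain $\tilde\sigma_m$ of
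$B(G(V_m))$. These chains satisfy (\ref{cocycle}), so they define a class
$\tilde u\in\HH^0(\xi_\bullet,\mathcal F_V)$. The reduction of
$\tilde\sigma_m$ is $\sigma_m$. Therefore the left vertical map sends
$\tilde u$ to $\pi^*u_d$, and so $\pi^*u_d=0$. As (\ref{inflation}) is
injective, $u_d=0$.
\end{proof}

\begin{thm}\label{main}
Let $d\ge 0$. The following conditions are equivalent.
\par {\rm (i)} The map $c_\C$ is bijective in degrees $\le d$.
\par {\rm (ii)} The map $c_F$ is bijective in degrees $\le d$ for every
algebraically closed field $F$ of characteristic different from $l$.
\par {\rm (iii)} Let $R$ be a strictly henselian local ring with residue
field $k$, which is either a $\q$-algebra or a perfect ring of
characteristic $p\ne l$. Then $H_i(G(R))\arr H_i(G(k))$ is bijective for
$i\le d$.
\par {\rm (iv)} For $i\le d$ the dimension of $H_i(G(\C))$ is less than
$2^{\aleph_0}$.
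\end{thm}
\begin{proof}
(i) $\Rightarrow$ (iv) The groups $H^i_\et(BG_\C,\z/l)$ are finite
dimensional.

(iv) $\Rightarrow$ (iii) By Lemma \ref{continuum} and Proposition
\ref{transfer}, condition (a) of Proposition \ref{criterion} holds in every
characteristic different from $l$. Hence so does condition (c). By
Hensel's lemma $R$ contains an algebraic closure $F_0$ of its prime field.
Now (\ref{ses}) shows that $H_i(G(F_0))$ maps isomorphically to both
$H_i(G(R))$ and $H_i(G(k))$ for $i\le d$.

(iii) $\Rightarrow$ (i) This is Jardine's argument \cite{jardine}. On the
\'etale site of smooth $\C$-schemes, let $\mathcal B$ be the complex of
sheaves associated to $U\mapsto B(G(U))$. It contains the constant complex
$B(G(\C))$, and $c_\C$ is obtained by applying $\mathrm{Ext}^i(-,\z/l)$ to
this inclusion. On the stalks at closed points the inclusion is split
injective. By (iii) the quotient has no homology sheaves in degrees
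$\le d$. So $c_\C$ is injective in degrees $\le d$ and surjective in
degrees $<d$.

In degree $d$ the obstruction to surjectivity lies in
$\mathrm{Hom}(\mathcal H_{d+1},\z/l)$, where $\mathcal H_{d+1}$ is the
homology sheaf of the quotient. It is given by composition with the
boundary map $\mathcal H_{d+1}\arr H_d(G(\C))$. This map is zero, by the
splitting on stalks.

(i) $\Rightarrow$ (ii) We have seen that (i) implies $\Hb_i(F)=0$ for
$i\le d$ and every $F$ as in (ii). So in these degrees the restriction
$H^i(G(F))\arr H^i(G(F_0))$ is bijective. The \'etale cohomology of $BG$
is unchanged by an extension of algebraically closed fields, and $c_F$ is
natural in $F$. Hence $c_F$ is bijective in degrees $\le d$ if and only if
$c_{F_0}$ is. In characteristic zero the latter follows from (i), by
taking $F=\C$. For $F_0=\Fbar$ it is the theorem of Friedlander and Mislin
\cite{FM} that $c_{\Fbar}$ is bijective for every connected reductive
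group and every $l\neq p$.

(ii) $\Rightarrow$ (i) is trivial.
\end{proof}

\section{Homology of $\GL_n$ with Steinberg coefficients}\label{steinberg}

For a commutative ring $R$, block sum and the shuffle map make
$\bigoplus_{n\ge0}B(\GL_n(R))$ a differential graded algebra, with an
extra grading by the rank $n$. Let $\cT_{n,e}(R)$ be the homology of its
bar construction in rank $n$ and degree $e$. We need two known properties
of these groups (see \cite{GKRW}, and compare \cite{AMP,BCGP}).

First, block sum is the product of an $E_\infty$-algebra. Therefore
$\cT(R)=\bigoplus\cT_{n,e}(R)$ is a graded commutative Hopf algebra,
naturally in $R$. Its product and coproduct preserve both gradings.

Second,
\begin{equation}\label{st}
\cT_{n,e}(\C)\simeq H_{e-n}(\GL_n(\C),\St_n\otimes\z/l).
\end{equation}
Indeed, the rank $n$ part of the bar construction is assembled from the
complexes $B(\GL_{n_1}(\C)\times\dots\times\GL_{n_r}(\C))$ with
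$n_1+\dots+n_r=n$, shifted by $r$. Each of these groups has the same
homology as the corresponding parabolic subgroup. So Shapiro's lemma and
the Solomon--Tits theorem give (\ref{st}).

\begin{thm}\label{gap}
Exactly one of the following holds.
\par {\rm (i)} The map $c_\C$ is bijective for all the groups $\GL_n$, and
for all $j<n(n-1)$ we have $H_j(\GL_n(\C),\St_n\otimes\z/l)=0$.
\par {\rm (ii)} There are $n\ge1$ and $j\ge 0$ such that
$H_{mj}(\GL_{mn}(\C),\St_{mn}\otimes \z/l)\neq 0$ for every $m\ge1$.
\end{thm}
\begin{proof}
The two statements are incompatible, since $mj<mn(mn-1)$ for large $m$.

Suppose that $c_\C$ is bijective for all $\GL_n$. Then the ring
$\bigoplus_nH_*(\GL_n(\C))$ is isomorphic to $\bigoplus_nH_*(BU(n))$. This
is a polynomial ring on classes of rank $1$ and degrees $0,2,4,\dots$. By
the Eilenberg--Moore spectral sequence, $\cT(\C)$ is additively a
subquotient of an exterior algebra on classes of rank $1$ and degrees
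$1,3,5,\dots$. In rank $n$ this algebra vanishes below degree $n^2$. Now
(\ref{st}) gives (i).

Suppose instead that $c_\C$ is not bijective for some general linear
group. By Proposition \ref{criterion}, Lemma \ref{continuum} and the proof
of (iii) $\Rightarrow$ (i) in Theorem \ref{main}, we have
$\Hb_*(\C)\ne0$ for some $G=\GL_n$. Choose $n$ minimal, and choose $e$
with $\Hb_{e-1}(\C)\neq0$ for this group. By Lemma \ref{continuum} this
space is infinite dimensional.

As in Lemma \ref{inj}, the map $\cT(\Qbar)\arr\cT(\C)$ is injective. Call
the elements of its image \emph{constant}. They form a subalgebra. Since
$n$ is minimal, all classes of rank less than $n$ are constant. Moreover,
in rank $n$ only the term $r=1$ of the bar construction changes its
homology when $\Qbar$ is replaced by $\C$. Thus
\[
\cT_{n,e}(\C)/\cT_{n,e}(\Qbar)\simeq \Hb_{e-1}(\C).
\]
So for every $m$ there are $z_1,\dots,z_m\in\cT_{n,e}(\C)$ whose classes
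$\bar z_i$ modulo constants are linearly independent.

Apply the iterated coproduct to $z_1\cdots z_m$. Take its component of
ranks $(n,\dots,n)$, and reduce each of the $m$ tensor factors modulo
constants. The coproduct is multiplicative. So in each term, a tensor
factor is either one of the $z_i$ or a product of classes of rank less
than $n$. In the second case the factor is constant and the term vanishes.
What remains is
\[
\sum_{s\in\Sigma_m}\pm\,\bar z_{s(1)}\otimes\dots\otimes\bar z_{s(m)},
\]
and this is not zero. Hence $\cT_{mn,me}(\C)\ne0$ for every $m$. By
(\ref{st}) we obtain (ii) with $j=e-n$.
\end{proof}

\begin{cor}
Suppose that there is a function $f$ with $f(n)/n\arr\infty$ such that
$H_j(\GL_n(\C),\St_n\otimes\z/l)=0$ for $j\le f(n)$ and all large $n$.
Then Friedlander's conjecture with coefficients $\z/l$ holds for every
$\GL_n$, in all degrees, over every algebraically closed field of
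characteristic different from $l$.
\end{cor}
\begin{proof}
The hypothesis excludes case (ii) of Theorem \ref{gap}. Now apply Theorem
\ref{main}.
\end{proof}

\section{Some generalizations}\label{general}

Friedlander's conjecture makes sense for any connected linear algebraic
group and any finite coefficients of order invertible in the field.
Theorem \ref{main} covers this generality.

\begin{cor}
Assume Milnor's conjecture for the complex reductive Lie groups. Let $H$
be a smooth connected linear algebraic group over an algebraically closed
field $F$, and let $M$ be a finite abelian group whose order is invertible
in $F$. Then $H^*_\et(BH,M)\arr H^*(H(F),M)$ is bijective.
\end{cor}
\begin{proof}
By the five lemma we may assume that $M=\z/l$. The quotient of $H$ by its
unipotent radical $U$ is isomorphic to $G_F$ for a split reductive group
scheme $G$ over $\z$. The group $U$ is an iterated extension of additive
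groups. So the variety $U$ is an affine space, and the discrete group
$U(F)$ has the homology of a point. Therefore neither side changes when
$H$ is replaced by $G_F$, and Theorem \ref{main} applies.
\end{proof}

\begin{rem}
(i) The assumption $l\neq p$ enters the proof of Proposition
\ref{transfer} twice: in Lemma \ref{levi}, and in the injectivity of
(\ref{inflation}). We do not know whether Milnor's conjecture with
coefficients $\z/p$ implies that $G(F)$ is $\z/p$-acyclic when $F$ is
algebraically closed of characteristic $p$.
\par (ii) We also do not know whether Friedlander's conjecture in all
positive characteristics implies Milnor's conjecture. Our argument moves
the vanishing of the generic class only from the generic fibre to the
closed fibre.
\end{rem}

\end{document}
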